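\documentclass[3p,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\H{\dot{\mathcal{H}}}
\def\X{\mathcal{X}}
\def\K{\mathcal{K}}
\def\W{\mathcal{W}}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\NN{\mathcal{N}}
\def\T{\mathsf{T}}
\def\Fl{\operatorname{Fl}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\td{\,{\rm d}}
\numberwithin{equation}{section}

\journal{}
\begin{document}

\begin{frontmatter}
\title{Scattering for the sub-quintic defocusing wave equation on $\R^3$ without symmetry or weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy-subcritical equation $u_{tt}-\Delta u+|u|^{p-1}u=0$ on $\R^3$. For $19/4\le p<5$ we prove that every solution with data in $(\dot H^{1/2}\cap\dot H^1)\times(\dot H^{-1/2}\cap L^2)$ scatters in that space. The data may be arbitrarily large, and no symmetry, spatial decay or a priori bound is assumed. The proof treats $|u|^{p-1}$ as a time-dependent potential, controlled by the energy flux through light cones. A convexity argument, valid for all $3<p<5$, bounds the total concentration of potential energy in space-time by a polynomial. This gives Strichartz estimates on infinite time intervals at each frequency. An iterated decomposition of the solution then yields enough decay of the potential energy for scattering.
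\end{abstract}
\end{frontmatter}

\section{Introduction}

Damping drives the solutions of a defocusing wave equation towards an attractor. When the damping is removed, the long-time behavior is decided by dispersion alone, and much less is known about it. We study the model problem
\begin{equation}\label{eq:problem}
\left\{\begin{array}{l}
u_{tt}-\Delta u+f(u)=0,\quad (t,x)\in\R\times\R^3,\\
u(0)=u_0,\quad u_t(0)=u_1,
\end{array}\right.
\end{equation}
where $u$ is real, $f(u)=|u|^{p-1}u$ and $3<p<5$. With $F(u)=|u|^{p+1}/(p+1)$, the conserved energy is
$$E(u)=\int_{\R^3}e\td x,\qquad e=\tfrac12u_t^2+\tfrac12|\nabla u|^2+F(u).$$
We write $\vec u=(u,u_t)$, $\Box=\partial_t^2-\Delta$ and $\H^s=\dot H^s(\R^3)\times\dot H^{s-1}(\R^3)$, and we set
$$q=2(p-1),\qquad \sigma=\frac{5-p}{p-1},\qquad \theta=\frac{p-1}{p+1}.$$
The scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ multiplies the energy by $\lambda^\sigma$. It preserves the norms of $L^q(\R^{1+3})$ and of $\H^{s_c}$, where $s_c=1-\sigma/2$.

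For the weakly damped equation with a mass term and a force, the range $3<p<5$ is well understood. Feireisl \cite{ef} constructed a global attractor. Liu, Meng and Sun \cite{lms} recently obtained unconditional well-posedness and a global attractor for forces in $H^{-1}(\R^3)$. Both results apply to all data in an unweighted Sobolev space. The corresponding statement for \eqref{eq:problem} is that every solution with data in such a space \emph{scatters}, that is, approaches a free wave as $t\to\pm\infty$. This is known for $p=5$ in $\H^1$ \cite{bs,bg}. For $3<p<5$ it is conjectured to hold in $\H^{s_c}$; see \cite[Remark 1.2]{dlmm}. The subcritical problem presents two difficulties.
\begin{enumerate}
\item \textbf{No control of low frequencies.} Nothing conserved lies below the critical regularity, so energy may drift to ever larger scales, where it is ever more nonlinear. For the Schr\"odinger equation, conservation of mass prevents this and leads to scattering in $H^1$ \cite{gvnls}.
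\item \textbf{No center.} The dilation and conformal identities give decay only relative to a point around which the data are localized. Data in a Sobolev space keep sending in waves from far away, and the energy of these waves tends to zero at no particular rate.
\end{enumerate}

Accordingly, the earlier scattering theorems for large data need an additional hypothesis.

\subsection*{Data with spatial decay}
Strauss \cite{strauss} proved scattering for smooth, decaying data and $3\le p<5$. His conformal method was extended in \cite{gvconf,hidano}. Yang \cite{yang} and Shen \cite{shen} weakened the decay assumption. In \cite{shen} it is $\int\la x\ra^\kappa e(0,x)\td x<\infty$ for some $\kappa>(5-p)/2$.

\subsection*{Radial data}
Dodson \cite{dod3,dodp} proved the conjecture for radial data and $3\le p<5$. Here the origin provides the center.

\subsection*{Solutions bounded in the critical space}
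Dodson, Lawrie, Mendelson and Murphy \cite{dlmm} proved that, for $3<p<5$, a solution scatters provided that its $\H^{s_c}$ norm stays bounded. Their theorem does not say which data produce such solutions.

\subsection*{\textbf{Scattering in an unweighted space}}
We remove all three hypotheses for an interval of powers. Put
$$\X=\H^{1/2}\cap\H^1\subset\H^{s_c}.$$
This space is translation invariant and contains $H^1\times(L^2\cap\dot H^{-1/2})$. The Lorentz invariant norm of $\H^{1/2}$ plays the part of the mass, but it is not conserved by \eqref{eq:problem}.

\begin{thm}[Scattering]\label{thm_scat}
Let $19/4\le p<5$ and $(u_0,u_1)\in\X$. Then the solution of \eqref{eq:problem} belongs to $L^{2(p-1)}(\R^{1+3})$ and is bounded in $\X$. There are solutions $u^\pm$ of $\Box u^\pm=0$ such that
$$\lim_{t\to\pm\infty}\|\vec u(t)-\vec u^\pm(t)\|_{\X}=0.$$
\end{thm}

As far as we know, this is the first scattering theorem for \eqref{eq:problem} with $3<p<5$ that covers all data in an unweighted Sobolev space without symmetry. It does not settle the full conjecture, because we need $p$ close to $5$ and data in $\X$ rather than in $\H^{s_c}$; see Remark \ref{rem_range}.

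The main new tool is an a priori estimate that needs no center. It holds for all finite energy solutions in the whole sub-quintic range.

\begin{thm}[A priori estimate]\label{thm_conc}
Let $3<p<5$. There are constants $C_1,C$, depending only on $p$, with the following property. Let $u$ solve \eqref{eq:problem} with $E(u)\le1$, let $0<\alpha\le1$, and put $R=(C_1/\alpha)^{2/\sigma}$. Tile $\R^{1+3}$ by cubes $I\times Q$ of side $R$, and let $\Omega_\alpha$ be the union of those for which $\sup_{t\in I}\int_QF(u(t))\td x>\alpha$. Then
$$\iint_{\Omega_\alpha}F(u)\td x\td t\le CR\,\alpha^{-4}.$$
\end{thm}

\noindent\textbf{Key observations.}
\begin{enumerate}
\item \textit{The flux replaces the Kato norm.} In \cite{lms} the solution is expanded around a stationary state, so that the potential does not depend on time. Here it must depend on time. The wave kernel lives on light cones, on which $F(u)$ has bounded integral, as J\"orgens \cite{jorgens} observed. A $TT^*$ argument turns this into smoothing estimates in the spirit of \cite{kato,bego}. The flux was also used to control free waves by Bringmann \cite{bring}.

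\item \textit{Concentrations can be counted.} An average of the functions $|x|*e$ over Lorentz frames is almost convex along causal segments. Its gradient is bounded and moves by a definite amount at each concentration. This is a version of the Morawetz estimate \cite{mor}, with a scale that varies in time as in \cite{nak,dodfoc}. The link between divergence-free tensors and convexity also underlies Serre's compensated integrability \cite{serre}.

\item \textit{Low frequencies emit little.} Theorem \ref{thm_conc} loses a power of the frequency, and four derivatives of $f$ win it back. The result is a long-time Strichartz estimate, a tool introduced by Dodson \cite{dodlts}.

\item \textit{Decay improves itself.} Suppose the potential energy is at most $\mu$, apart from a small dispersed part. Then incoming waves of frequency above $\mu^3$ pass through the solution almost unchanged, while those below carry energy $O(\mu^3)$. A Fourier truncation \cite{bou,kpv} and a weighted energy inequality therefore improve $\mu$ to $\mu^{7/5}$, after a time that is polynomial in $1/\mu$.
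\end{enumerate}

Section \ref{sec:frame} introduces the function spaces, and Section \ref{sec:str} proves the Strichartz estimates in them. Section \ref{sec:apriori} contains the proof of Theorem \ref{thm_conc} and the long-time estimate. Theorem \ref{thm_scat} is proved in Section \ref{sec:scat}.

Implicit constants depend only on $p$ and on fixed cut-off functions, unless a subscript indicates otherwise. The norm $\|\cdot\|_r$ is that of $L^r$ in space-time, and $\|\cdot\|$ is that of $L^2(\R^3)$.

\section{Function spaces associated with light cones}\label{sec:frame}

The letters $K,L,M,N$ denote elements of $2^\Z$. The multiplier $P_{\le N}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. We put $P_N=P_{\le N}-P_{\le N/2}$, $P_{>N}=1-P_{\le N}$, $u_N=P_Nu$, and so on. The \emph{spectrum} of a function is the support of its Fourier transform in $x$.

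\subsection{Finite energy solutions}
We use the following standard facts; see \cite{jorgens,gvcauchy,gvstr,ls}.

\begin{prop}\label{prop_std}
Let $3<p<5$.
\begin{itemize}
\item[(i)] For data in $(\dot H^1\cap L^{p+1})\times L^2$, problem \eqref{eq:problem} has a unique global solution that is continuous in this space and lies in $L^p_{\rm loc}(\R;L^{2p})$. It conserves energy, depends continuously on the data and propagates with speed at most one. It is $C^2$ if the data are in $C_c^\infty$.
\item[(ii)] If the data are in $\X$, then $\vec u\in C(\R;\X)$, and the quantity
$$\sup_t\|\vec u\|_\X+\|u\|_4+\||\nabla|^{1/2}u\|_4+\|u\|_q$$
is finite on bounded time intervals. For data small in $\X$, it is $\lesssim\|\vec u(0)\|_\X$ on $\R$.
\item[(iii)] If the data are in $\X$ and $u\in L^q([0,\infty)\times\R^3)$, then $u$ is bounded in $\X$ for $t\ge0$ and scatters in $\X$ as $t\to\infty$.
\end{itemize}
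\end{prop}

Parts (ii) and (iii) follow from the Strichartz estimates and the chain rule
\begin{equation}\label{eq:chain}
\||\nabla|^sf(u)\|_{4/3}\lesssim\|u\|_q^{p-1}\||\nabla|^su\|_4,\qquad s=0,\tfrac12.
\end{equation}

Let $\varphi:\R^3\to\R$ be $1$-Lipschitz. The energy flux through the graph $t=\varphi(x)$ is at most $E(u)$. For data in $C_c^\infty$ this gives
\begin{equation}\label{eq:flux}
\int_{\R^3}\bigl(F(u)+(1-|\nabla\varphi|)(e-F(u))\bigr)(\varphi(x),x)\td x\le E(u).
\end{equation}
Define
$$\Fl(U)=\sup_{\varphi}\ \sup_{d>0}\frac1d\iint_{|t-\varphi(x)|\le d}|U|^{p+1}\td x\td t,$$
where the first supremum is over all $1$-Lipschitz functions. By \eqref{eq:flux} and approximation, $\Fl(u)\lesssim E(u)$ for every finite energy solution.

\subsection{A Kato-type class of time-dependent potentials}
Fix a time interval $J$. Functions on $J\times\R^3$ are extended by zero. For dyadic $r\ge1/N$ put
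$$k_{N,r}(t,x)=\frac Nr\,\mathbf 1_{|t|\le r}\,\la N(|t|-|x|)\ra^{-10},\qquad
\|V\|_{\K_N}=\sum_{r\ge1/N}\Bigl(\frac rN\Bigr)^{1-\theta}\bigl\|k_{N,r}*|V|^{1/\theta}\bigr\|_\infty^\theta,$$
where the convolution is in space-time. For $\Sigma\subset2^\Z$ define
\begin{align*}
\|V\|_{\W_\Sigma}&=\inf_{V=V_1+V_2}\Bigl(\sum_{N\in\Sigma}\|V_1\|_{\K_N}+\|V_2\|_2\Bigr),\qquad
\|g\|_{Z_\Sigma}=\sup_{\|V\|_{\W_\Sigma}\le1}\||V|^{1/2}g\|_2,\\
\|g\|_{Y_\Sigma}&=\|g\|_{Z_\Sigma}+\||\nabla|^{-1}g_t\|_{Z_\Sigma}+\sup_{t\in J}\|\vec g(t)\|_{\H^{1/2}}.
\end{align*}
When $\Sigma=\{N\}$ we use the subscript $N$. The norms of $\W_\Sigma$ and $Z_\Sigma$ are monotone in the absolute value of the function, and all three norms are invariant under spatial translations. Enlarging $\Sigma$ increases the first norm and decreases the other two. Also, $\|g\|_4\le\|g\|_{Z_\Sigma}$ and $\||U|^{p-1}\|_{\W_\Sigma}\le\|U\|_q^{p-1}$. If $\omega\ge0$ and $\|\omega\|_{L^1(\R^3)}\lesssim1$, the Jensen and Minkowski inequalities give
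\begin{equation}\label{eq:avg}
\|(\omega*|U|)^{p-1}\|_{\W_\Sigma}\lesssim\||U|^{p-1}\|_{\W_\Sigma},\qquad
\|\omega*|g|\|_{Z_\Sigma}\lesssim\|g\|_{Z_\Sigma}.
\end{equation}
The same holds for averages over forward time translations in the first inequality. We use these properties without comment.

\begin{lemma}\label{lem_V}
Let $3<p<5$ and $\Fl(U)\lesssim1$.
\begin{itemize}
\item[(i)] If $\sup_t\int|U|^{p+1}\td x\lesssim\mu$, then
$\||U|^{p-1}\|_{\K_N}\lesssim(\mu^{p-3}N^{p-5})^{\frac1{p+1}}.$
\item[(ii)] If $\sup_{t\in I}\int_Q|U|^{p+1}\td x\lesssim\mu$ for each cube $I\times Q$ of a tiling of side $R$, then
$$\||U|^{p-1}\|_{\K_N}\lesssim(\mu^{p-3}N^{p-5})^{\frac1{p+1}}+(N^2R^{p-3})^{-\frac1{p+1}}.$$
\end{itemize}
\end{lemma}
\begin{proof}
Cover space-time by conical shells of thickness $1/N$ around the cone with a given vertex. This gives $k_{N,r}*|U|^{p+1}\lesssim1/r$. In case (i), integration in $x$ and then in $t$ also gives the bound $N\mu$. Since $1/2<\theta<1$,
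$$\sum_r(r/N)^{1-\theta}\min(1/r,N\mu)^\theta\lesssim\mu^{2\theta-1}N^{3\theta-2},$$
which is (i). In case (ii) the bound $N\mu$ holds for $1/N\le r\le R$, because then $k_{N,r}\lesssim\frac Nr\mathbf 1_{|t|\le r}\la x/R\ra^{-10}$. The terms with $r>R$ contribute $\lesssim N^{\theta-1}R^{1-2\theta}$.
\end{proof}

\subsection{A composition rule}
Let $\omega_N(x)=N^3\la Nx\ra^{-4}$, and put
$$U_N=\omega_N*|u|,\qquad u_M^*=\omega_M*|u_M|\lesssim U_M,\qquad V_{N,M}=(U_N+U_M)^{p-1}.$$
The next lemma is a pointwise form of Meyer's telescoping argument \cite{meyer}.

\begin{lemma}\label{lem_comp}
Let $p\ge4$ and $u\in L^{p+1}(\R^3)$. Then, for all $M,N$,
$$|f(u_{\le M})-f(u_{\le M/2})|\lesssim V_{N,M}\,u_M^*,\qquad
|\nabla^4f(u_{\le N})|\lesssim\sum_{M\le N}M^4\,V_{N,M}\,u_M^*.$$
\end{lemma}
\begin{proof}
We have $|\nabla^ju_{\le M}|\lesssim M^jU_M$ and $|\nabla^ju_M|\lesssim M^ju_M^*$. The first bound follows from the mean value theorem. For the second, $\nabla^4f(u_{\le N})$ is a sum of terms $f^{(l)}(u_{\le N})\Pi_N$, where
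$$\Pi_M=\prod_{i=1}^l\nabla^{j_i}u_{\le M},\qquad j_i\ge1,\quad \sum_ij_i=4.$$
Now $|f^{(l)}(u_{\le N})|\lesssim U_N^{p-l}$, $\Pi_N=\sum_{M\le N}(\Pi_M-\Pi_{M/2})$ and $|\Pi_M-\Pi_{M/2}|\lesssim M^4U_M^{l-1}u_M^*$.
\end{proof}

\section{Strichartz estimates with a time-dependent potential}\label{sec:str}

\begin{thm}\label{thm_str}
Let $\psi\in C_c^\infty(0,\infty)$, $\Sigma\subset2^\Z$ and $\Psi=\sum_{N\in\Sigma}\psi(|\nabla|/N)$. Let $g$ solve $\Box g=\Psi G$ on $J$, with data $\Psi(g_0,g_1)$ at the left endpoint of $J$. If $|G|\le V|\tilde g|$ with $V\ge0$, then
\begin{equation}\label{eq:str}
\|g\|_{Y_\Sigma}\lesssim\|(g_0,g_1)\|_{\H^{1/2}}+\|V\|_{\W_\Sigma}^{1/2}\|V^{1/2}\tilde g\|_2 .
\end{equation}
The last term is at most $\|V\|_{\W_\Sigma}\|\tilde g\|_{Z_\Sigma}$. If $V\in L^2$, it is also at most $\|V\|_2\|\tilde g\|_4$. The constant does not depend on $J$ or $\Sigma$.
\end{thm}
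\begin{proof}
Let $\mathcal T$ be the space-time convolution operator with kernel
$$c(t)\,|\nabla|^{-1}e^{\pm it|\nabla|}\psi(|\nabla|/N),\qquad c\equiv1\ \text{ or }\ c=\mathbf 1_{t>0}.$$
Split $\mathcal T=\sum_{r\ge1/N}\mathcal T_r$ according to $r/2<|t|\le r$, the first piece being $|t|\le1/N$. The kernel of $\mathcal T$ is $O(N^2\la Nt\ra^{-1}\la N(|t|-|x|)\ra^{-10})$, so that of $\mathcal T_r$ is $O(k_{N,r})$. For $A\ge0$, Plancherel's theorem and the Schur test give
$$\|\mathcal T_r\|_{L^2\to L^2}\lesssim r/N,\qquad
\|A^{1/2}\mathcal T_rA^{1/2}\|_{L^2\to L^2}\lesssim\|k_{N,r}*A\|_\infty.$$
Apply Stein's interpolation theorem to $A^{z/2}\mathcal T_rA^{z/2}$ with $A=V^{1/\theta}$, and sum in $r$. We obtain
\begin{equation}\label{eq:VTV}
\|V^{1/2}\mathcal TV^{1/2}\|_{L^2\to L^2}\lesssim\|V\|_{\K_N}.
\end{equation}

Sum \eqref{eq:VTV} over $N\in\Sigma$. With $c\equiv1$, applied to the dyadic pieces of $\Psi^2$, the $TT^*$ argument gives
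$$\|V^{1/2}e^{\pm it|\nabla|}\Psi\phi\|_2^2\lesssim\sum_{N\in\Sigma}\|V\|_{\K_N}\,\|\phi\|_{\dot H^{1/2}}^2.$$
Together with the classical $L^4$ Strichartz estimate, this bounds the homogeneous part of $g$.

For the Duhamel term, split both the source weight and the weight in the definition of $Z_\Sigma$ into a $\K$ part and an $L^2$ part. If both are $\K$ parts, use \eqref{eq:VTV} with $c=\mathbf 1_{t>0}$ and with the sum of the two normalized weights. If both are $L^2$ parts, use the classical retarded estimate from $L^{4/3}$ to $L^4$. In the mixed cases, the homogeneous estimates and their duals bound the operator without the restriction $t'<t$. It maps $L^{4/3}_t$ to $L^2_t$, or $L^2_t$ to $L^4_t$. The Christ--Kiselev lemma \cite{ck} allows us to impose $t'<t$, because the time exponent strictly increases. Finally, the $L^\infty_t\H^{1/2}$ bound is the dual of the homogeneous estimate. All these bounds concern half-waves, so they apply to $|\nabla|^{-1}g_t$ as well.
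\end{proof}

If the source is dominated by a sum of terms of the form $V|\tilde g|$, we split it accordingly and add the estimates.

\section{A priori estimates}\label{sec:apriori}

\subsection{Concentration of the potential energy}

\begin{proof}[Proof of Theorem \ref{thm_conc}]
Call the cubes of $\Omega_\alpha$ \emph{active}. Order their centers causally: $(t,x)\preceq(t',x')$ if $|x'-x|\le t'-t$. We claim that every chain has $\lesssim\alpha^{-4}$ elements.

The theorem follows from the claim. Indeed, by Mirsky's theorem \cite{mirsky}, a partially ordered set whose chains have at most $k$ elements is a union of $k$ antichains. The centers in an antichain lie on a $1$-Lipschitz graph $t=\varphi(x)$. Their cubes lie in $\{|t-\varphi(x)|\le2R\}$, where $\iint F(u)\lesssim R\Fl(u)\lesssim R$.

Finitely many active cubes stay active under small perturbations of the data. So in proving the claim we may assume that the data are in $C_c^\infty$ and that $E(u)\le2$. We write $F$ for $F(u)$, and $B(z,r)$ for a Euclidean ball in $\R^{1+3}$.

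\smallskip\noindent\textit{Step 1: the convex potential.}
The stress-energy tensor $\T$ is symmetric and divergence-free, and $|\T|\lesssim e$. On covectors $\nu=(\nu_0,\nu')$ it is given by
\begin{equation}\label{eq:T}
\begin{gathered}
\T(\nu,\nu)=(\nu'\cdot\nabla u-\nu_0u_t)^2+(|\nu'|^2-\nu_0^2)\,\ell,\\
\ell=\tfrac12(u_t^2-|\nabla u|^2)-F=\tfrac14\Box(u^2)+\tfrac{p-1}2F.
\end{gathered}
\end{equation}
For $n\in\R^3$ with $|n|\le10^{-2}$, put $\mathbf n=(1,-n)$ and
$$\Phi_n(z)=\int_{\R^3}|y|\,\T(\mathbf n,\mathbf n)\bigl(z-(n\cdot y,y)\bigr)\td y.$$
In the coordinates $(t-n\cdot x,x)$, this is the spatial convolution of $|x|$ with the time-time component of a symmetric divergence-free tensor. The conservation laws and \eqref{eq:flux} therefore give $|\nabla_{t,x}\Phi_n|\lesssim1$. For a vector $\zeta=(\zeta_0,\zeta')$ they also give
\begin{equation}\label{eq:hess}
\begin{gathered}
\partial_\zeta^2\Phi_n(z)=\int_{\R^3}\frac1{|y|}\sum_{i=1}^2\T(\nu_i,\nu_i)\bigl(z-(n\cdot y,y)\bigr)\td y,\\
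\nu_i=(\zeta_0-n\cdot\zeta')(0,\mathbf e_i)-(\zeta'\cdot\mathbf e_i)\,\mathbf n,
\end{gathered}
\end{equation}
where $\mathbf e_1,\mathbf e_2$ is an orthonormal basis of $y^\perp$. Here we used $\nabla^2|y|=|y|^{-1}\sum_i\mathbf e_i\otimes\mathbf e_i$.

Choose a probability density $\chi(\xi,n)=\chi_0(\xi)^4\chi_1(n)^4$ on $\R^4\times\R^3$. Here $\chi_0$ and $\chi_1$ are smooth and supported in $|\xi|\le11$ and $|n|\le10^{-2}$, and $\chi_0>0$ for $|\xi|\le10$. The derivatives of $\chi$ of order at most two are $O(\chi^{1/2})$. Define
$$W(z)=\iint\chi(\xi,n)\,\nabla_{t,x}\Phi_n(z+R\xi)\td\xi\td n,\qquad |W|\lesssim1.$$
We shall prove that $|W(z')-W(z)|\gtrsim\alpha$ whenever $z\preceq z'$ are distinct active centers. A bounded subset of $\R^4$ contains $\lesssim\alpha^{-4}$ points with this separation, so the claim will follow.

\smallskip\noindent\textit{Step 2: almost convexity.}
Write $z'-z=d\zeta$ with $\zeta=(1,\beta)$, $|\beta|\le1$ and $d\ge R$. Put $\eps=R^{-\sigma/2}=\alpha/C_1$, and for $0\le\tau\le d$ let
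\begin{gather*}
\rho(\tau)=R+\eps\min\{(\tau-R)_+,\,d-\tau\},\\
\phi(\tau)=\iint\chi(\xi,n)\,\Phi_n(z+\tau\zeta+\rho(\tau)\xi)\td\xi\td n.
\end{gather*}
The function $\rho$ is linear on at most three intervals, and $\rho(0)=\rho(d)=R$. The jumps of $\phi'$ are $O(\eps)$. Hence
\begin{equation}\label{eq:W}
\zeta\cdot(W(z')-W(z))\ge\int_0^d\phi''\td\tau-C\eps,
\end{equation}
where $\phi''$ is computed on each of these intervals by \eqref{eq:hess}, in the direction $\zeta+\rho'\xi$. By \eqref{eq:T},
$$\phi''=\iiint\frac{\chi}{|y|}\Bigl(\mathcal Q+\varkappa\,\tfrac{p-1}2F+\tfrac14\varkappa\,\Box(u^2)\Bigr)(\mathsf z)\td y\td\xi\td n,\qquad
\mathsf z=z+\tau\zeta+\rho\xi-(n\cdot y,y).$$
Here $\mathcal Q\ge0$ is the sum of the two squares coming from \eqref{eq:T}, and $\varkappa$ is a polynomial in $(\xi,n,y/|y|)$ with bounded coefficients. For $n=0$ and $\rho'=0$ we have $\varkappa=2-\sum_i(\beta\cdot\mathbf e_i)^2\ge1$. Thus $\varkappa\ge1/2$ in general, if $C_1$ is large.

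We integrate the term $\Box(u^2)$ by parts, after a smooth splitting into $|y|\le2\rho$ and $|y|\ge\rho$. For any function $g$, in the first region we use $(\nabla_{t,x}g)(\mathsf z)=\rho^{-1}\nabla_\xi[g(\mathsf z)]$. In the second we use
$$g_t(\mathsf z)=-|y|^{-2}\,y\cdot\nabla_n[g(\mathsf z)],\qquad
(\nabla g)(\mathsf z)=-\nabla_y[g(\mathsf z)]-n\,g_t(\mathsf z).$$
Each derivative gains a factor $(\rho+|y|)^{-1}$. So this term is bounded by the integral of $C|y|^{-1}\chi^{1/2}(\rho+|y|)^{-2}u^2$. Since $2/(p+1)\le1/2$, Young's inequality gives
$$C\chi^{1/2}(\rho+|y|)^{-2}u^2\le\tfrac14\chi F+C'(\rho+|y|)^{-3-\sigma}\,\mathbf 1_{\operatorname{supp}\chi}.$$
Consequently
\begin{equation}\label{eq:convex}
\phi''(\tau)\ge\iiint\frac\chi{|y|}\bigl(\mathcal Q+\tfrac14F\bigr)(\mathsf z)\td y\td\xi\td n-C\rho(\tau)^{-1-\sigma}.
\end{equation}
The total error is small:
\begin{equation}\label{eq:soft}
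\int_0^d\rho^{-1-\sigma}\td\tau\lesssim R^{-\sigma}/\eps=\eps.
\end{equation}

\smallskip\noindent\textit{Step 3: the gain from an active cube.}
Let $0<\tau<R$, so that $\rho=R$ and $\rho'=0$. Put $\Xi=\nabla u+\beta u_t$. Then
$$\mathcal Q=|\Xi_n\times y|^2/|y|^2,\qquad \Xi_n=(1-n\cdot\beta)\Xi+(n\cdot\Xi)\beta,\qquad |\Xi_n|\ge|\Xi|/2.$$
Restrict the integral in \eqref{eq:convex} to $|y|\le R$, and change variables from $\xi$ to $\mathsf z$. With $\mathcal B=B(z+\tau\zeta,8R)$ we get
\begin{equation}\label{eq:gain}
\phi''(\tau)\ge cR^{-2}\iint_{\mathcal B}(|\Xi|^2+F)-CR^{-1-\sigma}.
\end{equation}

Write $\beta=b\mathbf e$ with $|\mathbf e|=1$ and $0\le b\le1$. The density
$$e_{\mathbf e}=\tfrac12|\nabla u+\mathbf e\,u_t|^2+F$$
belongs to the conserved current $\T(\cdot,(1,-\mathbf e))$. This current is causal by the dominant energy condition. Hence $e_{\mathbf e}$ satisfies the local energy inequality on light cones in both time directions. As the cube centered at $z=(t_z,x_z)$ is active,
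$$\int_{|x-x_z|\le4R}e_{\mathbf e}(t)\td x\ge\alpha\qquad\text{for }|t-t_z|\le2R.$$
So the integral of $e_{\mathbf e}$ over $B(z+\tau\zeta,7R)$ is at least $4R\alpha$.

Next, with $u_{\mathbf e}=\mathbf e\cdot\nabla u$, and $\nabla_\perp$ the gradient orthogonal to $\mathbf e$,
$$|\Xi|^2+\tfrac{1-b^2}2(u_t^2-|\nabla u|^2)
=\tfrac{(1+b)^2}4(u_{\mathbf e}+u_t)^2+\tfrac{(1-b)^2}4(u_{\mathbf e}-u_t)^2+\tfrac{1+b^2}2|\nabla_\perp u|^2.$$
The right-hand side is at least $\frac14|\nabla u+\mathbf e\,u_t|^2$. By \eqref{eq:T}, therefore,
$$e_{\mathbf e}\le2|\Xi|^2+\tfrac{1-b^2}2\Box(u^2)+CF.$$
Integrate this against a cut-off supported in $\mathcal B$ and equal to one on $B(z+\tau\zeta,7R)$. Since $R^{-2}u^2\lesssim F+R^{-3-\sigma}$, we find
$$R\alpha\lesssim\iint_{\mathcal B}(|\Xi|^2+F)+R^{1-\sigma}.$$
Now \eqref{eq:gain} gives $\phi''\ge c\alpha/R-CR^{-1-\sigma}$ on $(0,R)$. With \eqref{eq:W}, \eqref{eq:convex} and \eqref{eq:soft} we conclude that
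$$\zeta\cdot(W(z')-W(z))\ge c\alpha-C\eps\ge c\alpha/2,$$
provided that $C_1$ is large.
\end{proof}

\subsection{The long-time Strichartz estimate}
From now on $19/4\le p<5$. Given $\mu>0$, let $K$ be the dyadic number with $\mu^3/2<K\le\mu^3$, and put
$$k=\tfrac{39}{10},\qquad \kappa_N=N^{-1/2}+K^{-1/2}(K/N)^k.$$
In particular, $\kappa_N\lesssim N^{-1/2}$ for $N\ge K/4$.

\begin{prop}\label{prop_lts}
There are $\delta,\mu_*>0$ with the following property. Let $u$ solve \eqref{eq:problem} with $E(u)\le1$, and let $\mu\le\mu_*$. Suppose that, on $J=[T,\infty)$,
$$|u|\le a+b,\qquad a,b\ge0,\qquad\sup_{t\in J}\int a^{p+1}\td x\le\mu,\qquad\|b\|_q\le\delta.$$
Then
\begin{equation}\label{eq:lts}
\|u_N\|_{Y_N}\lesssim\kappa_N\quad\text{for all }N,\qquad
\|V_{N,M}^{1/2}u_M^*\|_2\lesssim\kappa_M\quad\text{for }M\le N.
\end{equation}
\end{prop}
\begin{proof}
We work on $[T,T']$ and obtain bounds independent of $T'$. Put $y_N=\|u_N\|_{Y_N}$. The homogeneous part of \eqref{eq:str} and Duhamel's formula give $y_N\lesssim N^{-1/2}(1+\|f(u)\|_{L^1L^2})$. Thus $y=\sup_Ny_N/\kappa_N$ is finite.

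We may assume that $a\le|u|$, so that $\Fl(a)\lesssim1$. Define $\Lambda>0$ by $\mu^{p-3}\Lambda^{p-5}=\delta^{p+1}$. Since $(p-3)/(5-p)\ge7$, we have $\Lambda\lesssim_\delta\mu^7$, and we may assume that $\Lambda\le1$. As $(5-p)/(p+1)\le1/23$, Lemma \ref{lem_V}(i) gives
\begin{equation}\label{eq:Vall}
\|V_{N,M}\|_{\W_L}\lesssim\delta\max(1,\Lambda/L)^{1/23}\qquad\text{for all }L,M,N.
\end{equation}

For frequencies below $\Lambda$ we need Theorem \ref{thm_conc}. Suppose that $M<\Lambda$, and put $L=\min(N,M)$. Define $\alpha\le1$ by $\alpha^{p-3}L^{p-5}=\delta^{p+1}$. Split $|u|$ into its restrictions to $\Omega_\alpha$ and to the complement. This splits $U_N+U_M$ as $U^{\rm b}+U^{\rm g}$. Let $V^{\rm b}$ be the restriction of $V_{N,M}$ to $\{U^{\rm b}>U^{\rm g}\}$, and let $V^{\rm g}=V_{N,M}-V^{\rm b}$. The side length $R$ in Theorem \ref{thm_conc} satisfies $L^2R^{p-3}\ge\delta^{-(p+1)}$. Hence Lemma \ref{lem_V}(ii) gives
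\begin{equation}\label{eq:good}
\|V^{\rm g}\|_{\W_N}+\|V^{\rm g}\|_{\W_M}\lesssim\delta.
\end{equation}
On the other hand, Theorem \ref{thm_conc} gives
\begin{equation}\label{eq:bad}
\iint V^{\rm b}(u_M^*)^2\lesssim\iint(U^{\rm b})^{p+1}\lesssim\alpha^{-4-2/\sigma}\lesssim_\delta L^{-\frac{18-2p}{p-3}}\le L^{-34/7}.
\end{equation}

Now write
$$P_Nf(u)=P_N\Delta^{-2}\,\Delta^2f(u_{\le N})+\sum_{M>N}P_N\bigl(f(u_{\le M})-f(u_{\le M/2})\bigr),$$
and apply Lemma \ref{lem_comp} and Theorem \ref{thm_str}. For $M\ge\Lambda$ we use \eqref{eq:Vall} at the frequencies $N$ and $M$. For $M<\Lambda$ we use \eqref{eq:good} for $V^{\rm g}$, and \eqref{eq:Vall} and \eqref{eq:bad} for $V^{\rm b}$. This gives
\begin{equation}\label{eq:rec}
y_N\le CN^{-1/2}+C\delta\sum_M\min(1,M/N)^4\max(1,M/N)^{1/46}\,y_M+C_\delta\,b_N,
\end{equation}
where
$$b_N=\max(1,\Lambda/N)^{1/46}\sum_{M<\Lambda}\min(1,M/N)^4\min(N,M)^{-17/7}
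\lesssim\Lambda^{k-17/7}N^{-k}.$$
We have $\Lambda^{k-17/7}\lesssim_\delta\mu^{10.3}$, whereas $K^{k-1/2}\gtrsim\mu^{10.2}$. So $C_\delta b_N\le\kappa_N$ when $\mu_*$ is small in terms of $\delta$.

Moreover, $\kappa_M/\kappa_N\le(N/M)^k$ for $M\le N$, and $\kappa_M/\kappa_N\le(N/M)^{1/2}$ for $M\ge N$. Since $k<4$, the sum in \eqref{eq:rec} is $\lesssim y\kappa_N$. Therefore $y\le C+C\delta y$. We fix $\delta$ with $C\delta\le1/2$ and obtain the first bound in \eqref{eq:lts}.

The second bound follows from \eqref{eq:Vall} if $M\ge\Lambda$. If $M<\Lambda$, it follows from \eqref{eq:good}, \eqref{eq:bad} and the inequality $M^{-17/7}\le\Lambda^{k-17/7}M^{-k}$.
\end{proof}

\section{Scattering}\label{sec:scat}

\subsection{The weighted energy inequality}
We use a truncated Morawetz multiplier, as in \cite{pv}. Such multipliers were used to prove decay of the potential energy in \cite{shen}. We write $e[v]$ for the energy density of $v$.

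\begin{lemma}\label{lem_energy}
Let $v$ be a finite energy solution of $\Box v+f(v)=\NN$ on $[0,S]$, with $f(v),\NN\in L^1(0,S;L^2)$. Put $\varrho(x)=1/\max(|x|,S)$. Then
\begin{multline}\label{eq:decay}
\int F(v(S))\td x\le\bigl\||x|\varrho\,v_t(0)\bigr\|\,\|\nabla v(0)\|+\frac1S\int_0^S\!\!\int_{|x|>S}e[v]\td x\td t\\
+\int_0^S\!\!\int\NN\Bigl(\frac tSv_t+\varrho\,x\cdot\nabla v+\varrho\,v\Bigr)\td x\td t .
\end{multline}
If $\gamma\ge0$ is bounded, Lipschitz and nondecreasing, then for $0\le t\le S$
\begin{equation}\label{eq:ext}
\int\gamma(|x|-t)\,e[v](t)\td x\le\int\gamma(|x|)\,e[v](0)\td x+\int_0^t\!\!\int\NN\,\gamma(|x|-t')\,v_t\td x\td t'.
\end{equation}
\end{lemma}
\begin{proof}
The second inequality is the usual exterior energy estimate. For the first, put $\mathcal Av=\varrho(x\cdot\nabla v+v)$. Integration by parts, justified by mollification, gives
\begin{multline*}
\frac{\rm d}{{\rm d}t}\int v_t\,\mathcal Av=-\frac1S\int_{|x|<S}\bigl(e[v]+(p-3)F(v)\bigr)-\frac1{2S^2}\int_{|x|=S}v^2\\
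-\int_{|x|>S}\frac{|\nabla v|^2-v_r^2+(p-1)F(v)}{|x|}+\int\NN\,\mathcal Av,
\end{multline*}
where $v_r$ is the radial derivative. Hence $\mathcal J(t)=\frac tSE(v(t))+\int v_t\,\mathcal Av$ satisfies
$$\mathcal J'\le\frac1S\int_{|x|>S}e[v]+\int\NN\Bigl(\frac tSv_t+\mathcal Av\Bigr).$$
Now $\mathcal Av=|x|\varrho\,(v_r+v/|x|)$, $|x|\varrho\le1$ and $\|v_r+v/|x|\|=\|v_r\|$. Therefore $\mathcal J(S)\ge\int F(v(S))$, and $\mathcal J(0)$ is at most the first term on the right of \eqref{eq:decay}.
\end{proof}

For $\NN=0$, the exterior energy at time $t$ in \eqref{eq:decay} is at most $\int_{|x|>S-t}e(0)$. Dominated convergence then recovers the known fact that every finite energy solution of \eqref{eq:problem} satisfies
\begin{equation}\label{eq:qual}
\int F(u(t))\td x\to0\qquad(t\to\infty).
\end{equation}
Our task is to add a rate.

\subsection{A refined decomposition}
Let $u$ be as in Theorem \ref{thm_scat}. By scaling we may assume that $E(u)\le1$. We fix a large constant $C_0$, then a small $\eta>0$, and then a small $\mu_0>0$. All three depend only on $p$, and the implicit constants below do not depend on them.

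Since $C_c^\infty\times C_c^\infty$ is dense in $\X$, there is a solution $h$ of \eqref{eq:problem} such that $\|\vec h(0)\|_\X\le\eta$ and $\vec u(0)-\vec h(0)$ is supported in a ball $|x|\le R_0$. By Proposition \ref{prop_std},
\begin{equation}\label{eq:h}
\sup_t\|\vec h(t)\|_\X+\|h\|_4+\|h\|_q\lesssim\eta,\qquad u=h\ \text{ for }|x|\ge R_0+|t|.
\end{equation}
Bernstein's inequality gives, for $K\le1$,
\begin{equation}\label{eq:hlow}
\|\vec h_{\le K}(t)\|_{\H^1}^2+\int|h_{\le K}(t)|^{p+1}\td x\lesssim K,\qquad
\|h_{\le K}\|_q\lesssim K^{1-4/q}\le K^{1/3}.
\end{equation}

\begin{Def}\label{def_P}
Property $\mathbf P(T,\mu,\lambda)$ holds if there are $a,b\ge0$ on $[T,\infty)\times\R^3$ with
$$|u-h|\le a+b,\qquad\sup_{t\ge T}\int a^{p+1}\td x\le\mu,\qquad\|b\|_4\le\eta\lambda,\qquad\|b\|_q\le C_0\eta\lambda^\sigma.$$
\end{Def}

\begin{prop}\label{prop_step}
Let $\mu\le\mu_0$, $\mu^{1/25}\le\lambda\le1$ and $T\ge\max(R_0,\mu^{-7/2})$. Then
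$$\mathbf P(T,\mu,\lambda)\quad\Longrightarrow\quad\mathbf P\bigl(T\mu^{-3/2},\,\mu^{7/5},\,\lambda/2\bigr).$$
\end{prop}

The proof occupies this subsection and the next. Assume $\mathbf P(T,\mu,\lambda)$. We may take $a\le|u-h|$, so that $\Fl(a)\lesssim1$. Let $J=[T,\infty)$, let $K\sim\mu^3$ be as before, and let $\Sigma=\{N\ge K/4\}$. We omit the subscript $\Sigma$ from $\W$, $Z$ and $Y$.

Since $|u|\le a+(b+|h|)$, Proposition \ref{prop_lts} applies. Summing Lemma \ref{lem_V}(i) over $\Sigma$, and using $(4p-18)/(p+1)\ge1/6$ and $p-1>3$, we also have
\begin{equation}\label{eq:smallV}
\|a^{p-1}\|_\W\lesssim\mu^{1/6},\qquad\||u|^{p-1}\|_\W\lesssim\eta^3.
\end{equation}

We decompose $u=v+w$, where
\begin{align}
\Box w&=-P_{>K}\D,&\vec w(T)&=P_{>K}\vec h(T),\label{eq:w}\\
\Box v+f(v)&=-P_{\le K}\D,&\vec v(T)&=\vec u(T)-P_{>K}\vec h(T),\label{eq:v}
\end{align}
and $\D=f(u)-f(u-w)$. The component $w$ carries the incoming high frequencies.

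\begin{lemma}\label{lem_w}
Problem \eqref{eq:w} has a solution on $J$ with spectrum in $|\xi|\ge K$, which satisfies $\|w\|_Y+\|w\|_q\lesssim\eta$. It has finite energy and lies in $L^p_{\rm loc}(J;L^{2p})$. Moreover, $\tilde w=w-P_{>K}h$ satisfies
\begin{equation}\label{eq:tw}
\|\tilde w\|_4\le\eta\lambda/2,\qquad\|\tilde w\|_q\le C_0\eta(\lambda/2)^\sigma.
\end{equation}
\end{lemma}
\begin{proof}
Let $g^y=g(t,x+y)$ and $\Delta_yg=g^y-g$, and put
$$\|g\|_*=\|g\|_Y+\sup_{0<|y|\le1}|y|^{-1/2}\|\Delta_yg\|_Y.$$
The kernel of $P_N$ has mean zero, so $\|g_N\|_Y\lesssim\min(1,N^{-1/2})\|g\|_*$. Interpolation between $L^4_{t,x}$ and $L^\infty_t\dot H^{1/2}$, with Bernstein's inequality, gives
\begin{equation}\label{eq:bern}
\|g_N\|_q\lesssim N^{\frac{1-\sigma}2}\|g_N\|_Y,\qquad
\|g_N\|_{L^pL^{2p}}\lesssim N^{1-\frac5{2p}}\|g_N\|_Y.
\end{equation}
Both exponents lie in $(0,1/2)$. Hence $\|g\|_q+\|g\|_{L^pL^{2p}}\lesssim\|g\|_*$.

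We solve \eqref{eq:w} by contraction in the ball $\|w\|_*\le C_2\eta$, which is complete for the metric of $Y$. By \eqref{eq:h} and Theorem \ref{thm_str}, the free wave with the data in \eqref{eq:w} lies in half of this ball if $C_2$ is large. For $w$ in the ball and $|y|\le1$, put
$$V=(|u|+|u^y|+|w|+|w^y|+U_1)^{p-1}.$$
Then $\|V\|_\W\lesssim\eta^3$ by \eqref{eq:smallV}. Since $|\Delta_yu_{\le1}|\lesssim|y|U_1$, the mean value theorem gives
$$|\D|\lesssim V|w|,\qquad
|\Delta_y\D|\lesssim V\bigl(|\Delta_yw|+|\Delta_yu_{>1}|+|y|(|w|+|w^y|)\bigr).$$
By \eqref{eq:lts},
$$\|\Delta_yu_{>1}\|_Z\lesssim\sum_{N>1}\min(1,N|y|)\,N^{-1/2}\lesssim|y|^{1/2}.$$
So Theorem \ref{thm_str} bounds the Duhamel term by $C\eta^3$ in the norm $\|\cdot\|_*$. In the same way, the Duhamel term is Lipschitz in $Y$ with constant $C\eta^3$. This gives $w$. As $u,w\in L^p_{\rm loc}L^{2p}$, we have $\D\in L^1_{\rm loc}L^2$, and so $w$ has finite energy.

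The function $\tilde w$ has zero data and solves $\Box\tilde w=-P_{>K}(f(u)-f(v)-f(h))$. We have
$$|f(v+w)-f(v)-f(h)|\lesssim|v|^{p-1}|w|+|v||w|^{p-1}+(|w|+|h|)^{p-1}|w-h|.$$
Put $\tilde a=a+|h_{\le K}|$ and $G=|w|+|h|+b+|\tilde w|$. Since $w-h=\tilde w-h_{\le K}$ and $|v|\le\tilde a+b+|\tilde w|$, the right-hand side is bounded by a multiple of
$$(\tilde a^{p-1}+\tilde aG^{p-2})|w|+G^{p-1}(b+|\tilde w|)+|h_{\le K}|G^{p-2}(|w|+|h|).$$
Here $\|G^{p-1}\|_2\lesssim\eta^3$. By \eqref{eq:hlow} and Lemma \ref{lem_V}(i), $\|\tilde a^{p-1}\|_\W\lesssim\mu^{1/6}$. Young's inequality gives $\tilde aG^{p-2}\le\mu^{-1/8}\tilde a^{p-1}+\mu^{1/24}G^{p-1}$, so the first weight is $O(\mu^{1/24})$ in $\W$. By \eqref{eq:hlow}, the last weight is $O(\mu)$ in $L^2$. Theorem \ref{thm_str} now yields
$$\|\tilde w\|_Y\lesssim\eta^3(\eta\lambda+\|\tilde w\|_4)+\mu^{1/24}.$$
Since $\|\tilde w\|_4$ is finite and $\mu^{1/25}\le\lambda$, it follows that $\|\tilde w\|_Y\le\eta\lambda/2$.

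Finally, for $N\ge1$ the norms of $w_N$ and $h_N$ in $L^4_{t,x}\cap L^\infty_t\dot H^{1/2}$ are $O(\eta N^{-1/2})$. These are the only norms used in \eqref{eq:bern}. Therefore
$$\|\tilde w\|_q\lesssim\eta\sum_NN^{\frac{1-\sigma}2}\min(\lambda,N^{-1/2})\lesssim\eta\lambda^\sigma,$$
and \eqref{eq:tw} holds if $C_0$ is large.
\end{proof}

The forcing in \eqref{eq:v} does little work on $v$, uniformly in time. Below, $\partial_0=\partial_t$.

\begin{lemma}\label{lem_err}
Let $J'\subset J$ be a bounded interval, and let $\M=\sum_{j=0}^3c_j\partial_j+c_*$. Suppose that, on $J'$, the coefficients have spectrum in $|\xi|\le K/100$ and satisfy $|c_j|\lesssim1$ and $|\nabla_{t,x}c_j|+|c_*|\lesssim K$. Then
$$\Bigl|\int_{J'}\!\int(P_{\le K}\D)\,\M v\td x\td t\Bigr|\lesssim K^{11/23}.$$
\end{lemma}
\begin{proof}
Put $l=v_{\le K/8}$. Since $w$ has spectrum in $|\xi|\ge K$, we have $l=u_{\le K/8}$. By the assumption on the spectrum of the coefficients,
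$$P_{\le K}\M v=\M l+\sum_{K/4\le M\le4K}P_{\le K}\M v_M.$$
By \eqref{eq:lts} and Lemma \ref{lem_w}, $\|v-l\|_Z\lesssim K^{-1/2}$, and $\|\M v_M\|_Z\lesssim K^{1/2}$ for the terms of this sum. As $|\D|\lesssim(|u|+|w|)^{p-1}|w|$, the Cauchy--Schwarz inequality shows that the sum contributes $O(K^{1/2})$. It remains to estimate $\iint\D\,\M l$, and we write
$$\D=f'(l)\,w+O\bigl((|l|+|u|+|w|)^{p-2}(|v-l|+|w|)\,|w|\bigr).$$

\smallskip\noindent\textit{The remainder.} Its contribution is $O(K\,\|\,|v-l|+|w|\,\|_Z\|w\|_Z)=O(K^{1/2})$, once we know that
\begin{equation}\label{eq:Ml}
\bigl\||\M l/K|^{p-1}\bigr\|_\W\lesssim1.
\end{equation}
Since $|l|+|\nabla l|/K\lesssim U_K$, only $l_t$ needs an argument. Taylor's formula gives
$$K^{-1}|l_t(t)|\le|l(t)|+|l(t+K^{-1})|+K\int_t^{t+1/K}K^{-2}|l_{tt}|\td t'.$$
With $\tilde b=b+|h|$, the equation gives
$$|l_{tt}|\lesssim K^2U_K+\omega_K*a^p+\omega_K*\tilde b^p.$$
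Put $a_*=(\omega_K*a^{p+1})^{1/(p+1)}$. This function satisfies the hypotheses of Lemma \ref{lem_V}(i), so $\|a_*^{p-1}\|_\W\lesssim1$. Moreover, $a_*^{p-1}\lesssim(K^3\mu)^\theta\lesssim K^2$, because $\theta>3/5$. Hence $\omega_K*a^p\lesssim a_*^p\lesssim K^2a_*$. Next, $\|\tilde b^p\|_1\lesssim1$, because $4\le p\le q$. By Young's convolution inequality, the part of the time integral that comes from $\tilde b$ has $L^q$ norm $\lesssim K^{2-4/q}\le1$. This proves \eqref{eq:Ml}.

\smallskip\noindent\textit{The linear term.} We have $f'(l)\M l=\sum_jc_j\partial_jf(l)+p\,c_*f(l)$. Integration by parts gives
$$\iint w\,f'(l)\,\M l=\Bigl[\int c_0\,w\,f(l)\td x\Bigr]_{\partial J'}+\sum_{N\ge K}\iint f(l)\,g_N,$$
where $g_N=p\,c_*w_N-\sum_j\partial_j(c_jw_N)$. The function $g_N$ has spectrum in $N/4\le|\xi|\le4N$, and $\|g_N\|_Z\lesssim N$. Move $\Delta^2$ onto $f(l)$, and use Lemma \ref{lem_comp}, \eqref{eq:smallV} and the second bound in \eqref{eq:lts}. The sum over $N$ is then at most
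$$C\sum_{N\ge K}\sum_{M\le K/8}M^4\,\|V_{K/8,M}^{1/2}u_M^*\|_2\,\|\Delta^{-2}g_N\|_Z
\lesssim\sum_{N\ge K}N^{-3}\sum_{M\le K/8}M^4\kappa_M\lesssim K^{1/2}.$$
For the boundary term, $\|w(t)\|\lesssim K^{-1/2}$, and Bernstein's inequality gives $\|f(l(t))\|\lesssim K^{3\theta/2}$. The product is $K^{(p-2)/(p+1)}\le K^{11/23}$.
\end{proof}

\subsection{Decay of the potential energy}

\begin{proof}[Proof of Proposition \ref{prop_step}]
Apply Lemma \ref{lem_energy} to $v$ on $[T,T+S]$, where $S\ge4T$, with $\NN=-P_{\le K}\D$. Move the origin of time to $T$ and that of space to a point $x_0$. We average the resulting inequalities over $x_0$ against $K^3\varpi(Kx_0)$. Here $\varpi\ge0$ is a Schwartz function with integral one and spectrum in $|\xi|\le1/100$. The averaged multipliers then have spectrum in $|\xi|\le K/100$. Since $KT\gtrsim\mu^{-1/2}$, the points with $|x_0|>T$ have total weight $O(\mu^3)$.

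By \eqref{eq:h} and \eqref{eq:hlow}, $E(v(T))\lesssim1$. Moreover, $\vec v(T)=\vec h_{\le K}(T)$ for $|x|\ge2T$, so $v(T)$ has energy $O(K)$ in that region.

First take $\gamma\equiv1$ in \eqref{eq:ext}. Lemma \ref{lem_err} gives $E(v(t))\lesssim1$ for all $t\ge T$. Next take $\gamma=0$ on $(-\infty,3T]$, $\gamma=1$ on $[4T,\infty)$, and $\gamma$ linear in between. As $1/T\le K$, Lemma \ref{lem_err} applies again. It shows that the average over $x_0$ of
$$\int_{|x-x_0|\ge4T+t}e[v](T+t)\td x$$
is $O(K^{11/23})$ for every $t\ge0$.

We now bound the averages of the three terms on the right of \eqref{eq:decay}. The first is $O(T/S+K^{1/2})$, by the description of $\vec v(T)$. The second is $O(T/S+K^{11/23})$: we use the exterior bound for $t\le S-4T$, and the bound on the total energy for the remaining times. The third is $O(K^{11/23})$, by Lemma \ref{lem_err} and $1/S\le K$. Therefore
$$\int F(v(T+S))\td x\lesssim T/S+K^{11/23}\lesssim\mu^{33/23}\qquad\text{if }T+S\ge T\mu^{-3/2}.$$

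Finally, $u-h=v-h_{\le K}+\tilde w$. Take $a=|v|+|h_{\le K}|$ and $b=|\tilde w|$ in Definition \ref{def_P}. Since $33/23>7/5$, the last estimate, \eqref{eq:hlow} and \eqref{eq:tw} give $\mathbf P(T\mu^{-3/2},\mu^{7/5},\lambda/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_scat}]
By \eqref{eq:qual}, applied to $u$ and to $h$, property $\mathbf P(T_0,\mu_0,1)$ holds with $b=0$ for some $T_0\ge\max(R_0,\mu_0^{-7/2})$. Define
$$\mu_{j+1}=\mu_j^{7/5},\qquad T_{j+1}=T_j\,\mu_j^{-3/2},\qquad\lambda_j=2^{-j}.$$
The inequalities $\mu_j^{1/25}\le\lambda_j$ and $T_j\ge\mu_j^{-7/2}$ persist if $\mu_0$ is small. By Proposition \ref{prop_step}, $\mathbf P(T_j,\mu_j,\lambda_j)$ holds for every $j$.

We have $T_j=T_0(\mu_j/\mu_0)^{-15/4}$, and so $\mu_j$ is a constant multiple of $T_{j+1}^{-4/21}$. Use the $j$-th decomposition on $[T_j,T_{j+1})$, and recall that $h\in L^q$ and $\sum_j\lambda_j^\sigma<\infty$. We obtain, on $[T_0,\infty)$,
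\begin{equation}\label{eq:final}
|u|\le a+b,\qquad0\le a\le|u|,\qquad\int a^{p+1}\td x\lesssim_ut^{-4/21},\qquad b\in L^q.
\end{equation}

This rate is faster than the threshold $t^{-(5-p)/2}$ that appears in \cite{shen}, and we conclude by interpolation. Take $r_1>2$ close to $2$, and let $1/r_1+3/r_2=1/2$, so that $L^{r_1}_tL^{r_2}_x$ is an $\H^1$ Strichartz space. Define $\vartheta\in(0,1)$ and $r_0$ by
$$\frac1q=\frac\vartheta{p+1}+\frac{1-\vartheta}{r_2}=\frac\vartheta{r_0}+\frac{1-\vartheta}{r_1}.$$
As $r_1\to2$, we have $(p+1)/r_0\to(5-p)/2\le1/8<4/21$. Hence $a\in L^{r_0}_tL^{p+1}_x$ for a suitable $r_1$.

On an interval $[T,T']$ with $T\ge T_0$, put
$$\mathcal S(T')=\|u\|_{L^{r_1}L^{r_2}}+\||\nabla|^{1/2}u\|_4.$$
H\"older's inequality and \eqref{eq:final} give
$$\|u\|_q\le\|a\|_{L^{r_0}L^{p+1}}^\vartheta\,\mathcal S(T')^{1-\vartheta}+\|b\|_q\le\epsilon(T)\bigl(1+\mathcal S(T')\bigr),$$
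where $\epsilon(T)\to0$ as $T\to\infty$. The Strichartz estimates, \eqref{eq:chain} and conservation of energy give
$$\mathcal S(T')\le C+C\epsilon(T)^{p-1}\bigl(1+\mathcal S(T')\bigr)^p.$$
For $T$ large, a continuity argument bounds $\mathcal S(T')$ uniformly in $T'$. Thus $u\in L^q([T,\infty)\times\R^3)$, and Proposition \ref{prop_std} gives boundedness and scattering in $\X$ for positive times. Negative times follow by time reversal.
\end{proof}

\begin{remark}\label{rem_range}
We do not claim that $19/4$ is optimal. The restriction is imposed by the comparison of $\Lambda^{k-17/7}$ with $K^{k-1/2}$ in Proposition \ref{prop_lts}. There the polynomial loss in Theorem \ref{thm_conc} competes with the finite smoothness of $f$ at the origin. The assumption in $\H^{1/2}$ makes the incoming energy below frequency $K$ as small as $K$. For data in $\H^{s_c}$ that energy is only $o(K^\sigma)$, and our iteration does not close. The remaining powers, and scattering in the whole of $\H^{s_c}$, are left open.
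\end{remark}

\end{document}
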